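\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Property}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cw}{\mathcal W}
\newcommand{\ce}{\mathcal E}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cn}{\mathcal N}
\newcommand{\cj}{\mathcal J}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ft}{\mathfrak t}
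\newcommand{\xd}{\mathsf d}
\newcommand{\xb}{\mathsf b}
\newcommand{\xc}{\mathsf c}
\newcommand{\xx}{\mathsf x}
\newcommand{\xs}{\mathsf s}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\title{Orthosymplectic $\cw$-superalgebras as truncations\\ of shifted twisted super-Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give generators and relations for the quantum finite $\cw$-superalgebra attached to an arbitrary nilpotent element in the even part of $osp(M|2n)$: it is the truncation of a shifted twisted super-Yangian. The Jordan blocks may have any sizes, of either parity. As a special case, we obtain a presentation of every finite $\cw$-algebra of type $B$, $C$ or $D$. We also prove the type $D$ isomorphism expected by Lu, Peng, Tappeiner, Topley and Wang.
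\end{abstract}

\tableofcontents

\section{Introduction}

A finite $\cw$-algebra is built by Hamiltonian reduction from a Lie algebra and a nilpotent element $e$. The construction gives the size of the algebra, but not its relations. For classical Lie algebras, the relations have been sought among those of Yangians since Ragoucy and Sorba \cite{RS} treated type $A$ with $e$ rectangular, that is, with Jordan blocks of equal size. Ragoucy \cite{Ra} then related the rectangular orthogonal and symplectic cases, at the Poisson level, to the twisted Yangians of Olshanski \cite{Ol,Mo}.

Briot and Ragoucy \cite{BR} carried both results over to superalgebras. For rectangular $e$, they identified the Poisson $\cw$-superalgebras of $gl(Mp|Np)$ and $osp(Mp|2np)$ with truncations of the super-Yangian and of the twisted super-Yangian \cite{BR2}. Their argument assumes that certain brackets vanish. On the quantum side, they take the truncated twisted super-Yangian as the quantization, without comparing it to the quantum Hamiltonian reduction.

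Type $A$ has since been settled for all nilpotent elements. Brundan and Kleshchev \cite{BK1,BK2} did this for $gl(N)$ by means of shifted Yangians, and Peng \cite{Pe} did it for $gl(M|N)$, after the principal case \cite{BBG}.

In types $B$, $C$, $D$, Brown \cite{Br1} proved the quantum rectangular case. De Sole, Kac and Valeri \cite{DKV} attached a Lax operator of twisted Yangian type to the largest Jordan blocks of any $e$, and Brown \cite{Br2} found generators when all block sizes have the same parity. Under this parity condition, and following the Poisson results of \cite{TT}, Lu, Peng, Tappeiner, Topley and Wang \cite{LPTTW} identified the $\cw$-algebra with a truncated shifted twisted Yangian in types $B$ and $C$, and in type $D$ when $e$ has two blocks. They reduced the other type $D$ cases of equal parity to a conjecture on the centre, and left open the presentation of the remaining $\cw$-algebras. For $osp(M|2n)$ we know of no general quantum result, even for rectangular $e$.

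\medskip

In this article we remove all these restrictions. Theorem \ref{thm.main} presents the quantum $\cw$-superalgebra of $osp(M|2n)$ for every nilpotent element of the even part. Section \ref{sec.tw} lists relations obeyed by the Gauss components of any solution of the RSRS relation. Section \ref{sec.sh} uses them to define shifted twisted super-Yangians, and bounds the size of these algebras. Section \ref{sec.W} realizes the relations in the $\cw$-superalgebra. Section \ref{sec.iso} proves the isomorphism, and deduces the quantum form of the orthosymplectic theorem of \cite{BR} and the type $D$ statement of \cite{LPTTW}. Conventions and calculations are in two appendices. We do not classify representations.

Several ingredients come from earlier work. The shape of the presentation follows \cite{BK1,BK2,LPTTW}. Quasideterminants were used to produce elements of $\cw$-algebras in \cite{BK2,DKV}. Discarding the polynomial parts of the triangular Gauss factors is a standard step for slices in affine Grassmannians \cite{FKPRW}. Here we perform this step at the quantum level, on operators acting in the module that defines the reduction. This replaces the theory of symplectic singularities used in \cite{LPTTW}, and it requires no information on the centre.

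\section{Twisted super-Yangians\label{sec.tw}}

We work over $\CC$. Formulas are written as if all indices were even, and the signs are supplied by the rule of appendix \ref{app.signs}. Thus $[\,,]$ is the supercommutator, and repeated indices are summed. The inverse of a matrix $A$ is denoted by $\wt A$.

For a series $\phi(u)$, we write $\phi^-$ for the part with negative powers of $u$, and $\Res\phi$ for the coefficient of $u^{-1}$. We also set
\[
\phi^+=\phi-\phi^-,\qquad \phi[u,v]=\frac{\phi(u)-\phi(v)}{u-v}.
\]
Our series belong to a ring $\ce\langle u\rangle$ of completed Laurent series over a complete filtered superalgebra $\ce$, described in appendix \ref{app.series}.

\subsection{The RSRS relation}

Let $M$ be a finite-dimensional superspace and $S(u)=(S_{ij}(u))$ a bilinear form on $M$ with values in $\ce\langle u\rangle$. Let $P$ be the graded flip and $Q$ its partial transpose, so that $Q^2=(\sdim M)Q$. Put $R(u)=1-P/u$ and $R'(u)=1+Q/u$. We call $S$ a \emph{solution of parameter $\kappa$} if
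\begin{equation}\label{rsrs}
R(u-v)\,S_1(u)\,R'(u+v+\kappa)\,S_2(v)=S_2(v)\,R'(u+v+\kappa)\,S_1(u)\,R(u-v).
\end{equation}
In components, this reads
\begin{gather}
\Sigma_{ik,jl}(u,v)-\frac{\Sigma_{ki,jl}(u,v)}{u-v}=\Sigma_{ki,lj}(v,u)-\frac{\Sigma_{ki,jl}(v,u)}{u-v},\label{comp}\\
\text{where}\qquad \Sigma_{ik,jl}(u,v)=S_{ij}(u)S_{kl}(v)+\frac{S_{ik}(u)S_{jl}(v)}{u+v+\kappa}.\nonumber
\end{gather}

\begin{defi}\label{def.tw}
Let $p\in\ZZ$, and let $J$ be an even nondegenerate form on $M$ with $J_{ji}=(-1)^{p-1}J_{ij}$. The twisted super-Yangian $Y(M,J,p)$ is generated by the coefficients of $S(u)=Ju^p+\sum_{r\geq1}S^{(r)}u^{p-r}$, subject to (\ref{rsrs}) with $\kappa=0$ and to
\begin{equation}\label{sym}
S_{ij}(u)+S_{ji}(-u)=S_{ij}[u,-u].
\end{equation}
\end{defi}

To recover the usual normalization \cite{Mo,BR2}, put $s(u)=u^{-p}S(u)$ for even $p$, and $s(u)=u^{1-p}(u+\frac12)^{-1}S(u)$ for odd $p$. Then (\ref{sym}) becomes
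\[
s_{ji}(-u)=(-1)^{p-1}s_{ij}(u)+\frac{s_{ij}(u)-s_{ij}(-u)}{2u}.
\]
The two signs are exchanged by reversing the parity of $M$ and the sign of $u$. The advantage of (\ref{sym}) is that it has the same form for both.

\subsection{Gauss decomposition}

Fix $M=M_1\oplus\dots\oplus M_m$ with all $M_a\neq0$, and put $n_a=\sdim(M_1\oplus\dots\oplus M_a)$, $n_0=0$. A solution $S$ is \emph{decomposable} if its restriction to each $M_1\oplus\dots\oplus M_a$ is invertible. Then $S=FDE$ in a unique way, where $D=\mathrm{diag}(D_1,\dots,D_m)$, and $F=(F_{ba})$, $E=(E_{ab})$ are lower and upper block unitriangular. We allow $E$ and $F$ to contain nonnegative powers of $u$. Define
\begin{equation}\label{BC}
B_a=E_{a,a+1}^-,\qquad C_a=\big(E_{a,a+2}-B_aE_{a+1,a+2}^+\big)^-,
\end{equation}
with the row index written as a superscript. We use the abbreviations
\begin{equation}\label{abbr}
\theta_a=\Res B_a,\qquad \bar C_a=C_a-B_aB_{a+1},\qquad H_a(u)^{ki}_{jl}=\wt D_a(u)^{ki}\,D_{a+1}(u)_{jl}.
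\end{equation}

\begin{prop}\label{prop.rel}
Let $S$ be a decomposable solution of parameter $\kappa$. Then
\begin{gather}
D_a\text{ is a solution of parameter }\kappa+n_{a-1},\label{r1}\\
\begin{gathered}
{}[D_a(u),D_b(v)]=0\ \ (b\neq a),\qquad [B_a(u),D_b(v)]=0\ \ (b\neq a,a+1),\\
{}[B_a(u),B_b(v)]=0\ \ (|a-b|>1),
\end{gathered}\label{r2}
\end{gather}
where (\ref{r2}) is meant entry by entry. With $u^*=-u-\kappa-n_a$, one has
\begin{align}
H_a(u)^{ik}_{lj}-H_a(u^*)^{ki}_{jl}&=H_a[u,u^*]^{ik}_{jl},\label{r3}\\
[B_a(v)^k_l,D_a(u)_{ij}]&=\delta^k_j\,D_a(u)_{iq}B_a[u,v]^q_l+\delta^k_i\,B_a[u^*,v]^q_lD_a(u)_{qj},\label{r4}\\
[B_a(v)^k_l,D_{a+1}(u)_{ij}]&=-D_{a+1}(u)_{il}B_a[u,v]^k_j-B_a[u^*,v]^k_iD_{a+1}(u)_{lj},\label{r5}\\
[B_a(u)^i_j,B_a(v)^k_l]&=(u-v)B_a[u,v]^k_jB_a[u,v]^i_l-H_a^-[u^*,v]^{ki}_{jl},\label{r6}\\
[B_a(u)^i_j,B_{a+1}(v)^k_l]&=\delta^k_j\big(B_a[u,v]B_{a+1}(v)-C_a[u,v]\big)^i_l.\label{r7}
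\end{align}
Finally, with all series taken at the same point, one has the Serre relations
\begin{align}
[(\theta_a)^i_j,(C_a)^k_l]&=(B_a)^k_j(C_a)^i_l-\big((H_a)^{ki}_{jq}(B_{a+1})^q_l\big)^-,\label{r8}\\
[(\theta_{a+1})^i_j,(\bar C_a)^k_l]&=(\bar C_a)^k_j(B_{a+1})^i_l+\big((B_a)^k_q(H_{a+1})^{qi}_{jl}\big)^-,\label{r9}\\
\big[(\theta_{a+1})^i_j,[(\bar C_a)^k_s,(\theta_{a+2})^t_l]\big]&=\delta^t_s\,(\bar C_a)^k_j(C_{a+1})^i_l\nonumber\\
&\quad+\delta^t_s\big((B_a)^k_q(H_{a+1})^{qi}_{jq'}(B_{a+2})^{q'}_l\big)^-.\label{r10}
\end{align}
\end{prop}

The proof is in appendix \ref{app.rel}. What matters for us is that $E^+$ does not occur in these relations, and that nothing is assumed about the leading terms of the $D_a$.

\section{Shifted twisted super-Yangians\label{sec.sh}}

\subsection{Definition and truncation}

A \emph{datum} $\pi=(M_a,J_a,p_a)_{1\leq a\leq m}$ consists of integers $1\leq p_1\leq\dots\leq p_m$ and of nonzero finite-dimensional superspaces $M_a$, with even nondegenerate forms $J_a$ such that $(J_a)_{ji}=(-1)^{p_a-1}(J_a)_{ij}$. We put $\sigma_a=p_{a+1}-p_a$. These shifts may be odd.

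\begin{defi}\label{def.sh}
The shifted twisted super-Yangian $Y_\pi$ is generated by the coefficients of
\[
D_a(u)=J_au^{p_a}+\sum_{r\geq1}D_a^{(r)}u^{p_a-r},\qquad B_a(u)=\sum_{r\geq1}B_a^{(r)}u^{-r},\qquad C_a(u)=\sum_{r\geq1}C_a^{(r)}u^{-r},
\]
with $a\leq m$, $a\leq m-1$ and $a\leq m-2$ respectively. The relations are (\ref{r1})--(\ref{r10}), with $\kappa=0$ and the notation (\ref{abbr}), together with (\ref{sym}) for $D_1$.

The truncation $\bar Y_\pi$ is the quotient of $Y_\pi$ by the relations
\begin{equation}\label{trunc}
D_1^-=0,\qquad (D_1B_1)^-=0,
\end{equation}
the second of which is omitted when $m=1$.
\end{defi}

For $m=1$, $Y_\pi$ is the algebra of definition \ref{def.tw}. The generators $C_a$ are only a convenience, since the residue of (\ref{r7}) in $v$ is
\begin{equation}\label{Cbr}
[B_a(u)^i_j,(\theta_{a+1})^k_l]=\delta^k_j\,C_a(u)^i_l.
\end{equation}

\subsection{The linearized relations}

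Give $D_a^{(r)}$, $B_a^{(r)}$, $C_a^{(r)}$ the degrees $r$, $r+\frac12\sigma_a$, $r+\frac12(\sigma_a+\sigma_{a+1})$. Give an iterated commutator of $k$ generators the sum of their degrees minus $k-1$; this is at least $1$. Filter $Y_\pi$ by the total degree of products of iterated commutators.

By construction, $\gr Y_\pi$ is supercommutative and has a Poisson bracket of degree $-1$. Let $I$ be its part of positive degree. Then $\fy_\pi=I/I^2$ is a graded Lie superalgebra, generated by the classes $\xd_a^{(r)}$, $\xb_a^{(r)}$, $\xc_a^{(r)}$ of the generators. A homogeneous lift of $\fy_\pi$ to $I$ gives a surjection
\begin{equation}\label{surj}
\Sym(\fy_\pi)\longrightarrow\gr Y_\pi.
\end{equation}
The same construction applied to $\bar Y_\pi$ gives a quotient $\bar\fy_\pi$ of $\fy_\pi$.

To obtain relations in $\fy_\pi$, we keep the terms of top degree and discard products. In particular $u^*$ becomes $-u$. From (\ref{sym}) and (\ref{r3}) we get, by induction on $a$,
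\begin{equation}\label{l0}
(\xd_a^{(r)})_{ji}=(-1)^{p_a+r-1}(\xd_a^{(r)})_{ij}.
\end{equation}
From (\ref{r4}), (\ref{r6}), (\ref{r7}) and (\ref{r8}) we get
\begin{align}
[(\xd_a^{(r)})_{ij},(\xb_a^{(s)})^k_l]&=\big(\delta^k_j(J_a)_{iq}+(-1)^r\delta^k_i(J_a)_{qj}\big)(\xb_a^{(r+s-1)})^q_l,\label{l1}\\
[(\xb_a^{(1)})^i_j,(\xb_a^{(r)})^k_l]&=(\wt J_a\xd_a^{(r+\sigma_a)}\wt J_a)^{ki}(J_{a+1})_{jl}-(\wt J_a)^{ki}(\xd_{a+1}^{(r+\sigma_a)})_{jl},\label{l2}\\
[(\xb_a^{(r)})^i_j,(\xb_{a+1}^{(s)})^k_l]&=\delta^k_j(\xc_a^{(r+s-1)})^i_l,\label{l3}\\
[(\xb_a^{(1)})^i_j,(\xc_a^{(r)})^k_l]&=-(\wt J_a)^{ki}(J_{a+1}\xb_{a+1}^{(r+\sigma_a)})_{jl}.\label{l4}
\end{align}

There are unique matrices $\xx_{ab}^{(r)}$, for $a<b$, such that $\xx_{a,a+1}^{(r)}=\xb_a^{(r)}$ and
\begin{equation}\label{defx}
[(\xx_{ab}^{(r)})^i_j,(\xb_b^{(s)})^k_l]=\delta^k_j\,(\xx_{a,b+1}^{(r+s-1)})^i_l.
\end{equation}
For $b=a+1$ this is (\ref{l3}). For larger $b$, the matrix $\xx_{a,b-1}$ commutes with $\xb_b$ by (\ref{r2}). Induction and the Jacobi identity then give
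\[
\delta^{q'}_q\,[(\xx_{ab}^{(r)})^i_j,(\xb_b^{(s)})^k_l]=\delta^k_j\,[(\xx_{a,b-1}^{(1)})^i_q,(\xc_{b-1}^{(r+s-1)})^{q'}_l].
\]
Hence the left side of (\ref{defx}) is proportional to $\delta^k_j$ and depends on $r,s$ only through $r+s$, as required.

\begin{prop}\label{prop.span}
The entries of the $\xd_a^{(r)}$ and $\xx_{ab}^{(r)}$, $r\geq1$, span $\fy_\pi$. Those with $r\leq p_a$ span $\bar\fy_\pi$.
\end{prop}

\prf
Let $\fd$ be the span of the entries of all the $\xd_a^{(r)}$. Let $\fx_{ab}$ be the span of the entries of the $\xx_{ab}^{(r)}$, and $\ft_c$ that of the entries of $\xb_c^{(1)}$. By (\ref{l1}), the bracket with $\frac12(\wt J_a)^{ji}(\xd_a^{(2)})_{ij}$ sends $\xb_a^{(s)}$ to $\xb_a^{(s+1)}$. So $\fd$ and the $\ft_c$ generate $\fy_\pi$, and it is enough to show that they preserve $\fd+\sum\fx_{ab}$.

Relations (\ref{r1}), (\ref{r2}), (\ref{r4}) and (\ref{r5}) give $[\fd,\fd]\subset\fd$ and $[\fd,\fx_{ab}]\subset\fx_{ab}$. By (\ref{r2}) and (\ref{defx}),
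\begin{equation}\label{rebr}
[\fx_{ab},\fx_{a'b'}]=0\quad(b<a'),\qquad [\fx_{ac},\fx_{cb}]=\fx_{ab}\quad(a<c<b).
\end{equation}
This settles $[\ft_c,\fx_{ab}]$ unless $a\leq c<b$. Relations (\ref{r6}) and (\ref{r8})--(\ref{r10}) give
\[
[\ft_c,\fx_{c,c+1}]\subset\fd,\quad [\ft_c,\fx_{c,c+2}]\subset\fx_{c+1,c+2},\quad [\ft_c,\fx_{c-1,c+1}]\subset\fx_{c-1,c},\quad [\ft_c,\fx_{c-1,c+2}]=0.
\]
Any other $\fx_{ab}$ with $a\leq c<b$ is obtained from $\fx_{c,c+2}$, $\fx_{c-1,c+1}$ or $\fx_{c-1,c+2}$ by bracketing with $\fx_{a,c-1}$, with $\fx_{c+2,b}$, or with both. These two spaces commute with $\ft_c$. By (\ref{rebr}), $[\ft_c,\fx_{ab}]$ then lies in $\fx_{c+1,b}$, in $\fx_{ac}$, or is zero, respectively. This proves the first claim.

In $\bar\fy_\pi$, the relations (\ref{trunc}) give $\xd_1^{(r)}=0$ and $\xb_1^{(r)}=0$ for $r>p_1$. Suppose that $\xd_a^{(r)}$ and $\xb_a^{(r)}$ vanish for $r>p_a$. Then so do all the $\xx_{ab}^{(r)}$, by (\ref{defx}), including $\xc_a^{(r)}$. Now (\ref{l2}) and (\ref{l4}) show that $\xd_{a+1}^{(r)}$ and $\xb_{a+1}^{(r)}$ vanish for $r>p_a+\sigma_a=p_{a+1}$.
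\finprf

\section{$\cw(osp(V),e)$ superalgebras\label{sec.W}}

\subsection{Definition of $\cw(\fg,e)$}

Let $V\neq0$ be a finite-dimensional superspace with an even nondegenerate supersymmetric form $g$, and let $\fg=osp(V)$. Purely even and purely odd $V$ give the orthogonal and symplectic Lie algebras. We have $\fg\simeq\Lambda^2V$, spanned by the maps $X(\xi,\eta):\zeta\mapsto\xi\,g(\eta,\zeta)-\eta\,g(\xi,\zeta)$, and
\begin{equation}\label{osp}
[X_{ij},X_{kl}]=g_{kj}X_{il}-g_{il}X_{kj}-g_{ik}X_{jl}+g_{jl}X_{ki}.
\end{equation}

Let $e\in\fg_{\bar0}$ be nilpotent, and complete it to an $sl(2)$-triple $(e,h,f)$, which is zero if $e=0$. By \emph{weight} we mean an eigenvalue of $h/2$. With $\fg_j$ the subspace of weight $j$, set
\[
\fm=\fg_{\leq-1},\qquad \fn=\fg_{\leq-1/2},\qquad \fp=\fg_{\geq-1/2},\qquad \chi(X(\xi,\eta))=-g(\xi,e\eta).
\]
Thus $\chi$ is the pairing with $e$ for a nondegenerate invariant form on $\fg$. Following \cite{GG,DK}, we define
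\[
\cq=U(\fg)\big/U(\fg)\{y-\chi(y):y\in\fm\},\qquad \cw=\cw(\fg,e)=\cq^{\ad\fn}.
\]
Multiplication of representatives makes $\cw$ a superalgebra and $\cq$ a right $\cw$-module. We write $\bar1$ for the class of $1$.

The Kazhdan filtration puts $\fg_j$ in degree $j+1$. Then $\gr\cq=\Sym(\fp)$, whose generators have positive degree. The subalgebra $\gr\cw$ has a Poisson bracket of degree $-1$. We need only the following elementary part of the PBW theorem for $\cw$, in which $\fg^e$ is the centralizer of $e$.

\begin{lem}\label{lem.W}
A graded projection $\fp\to\fg^e$ induces an injection $\gr\cw\to\Sym(\fg^e)$. The linear term of an element of $\gr\cw$ lies in $\fg^e$. The linear term of a Poisson bracket is the bracket of the linear terms.
\end{lem}

\prf
An element $y\in\fn$ acts on $\Sym(\fp)$ by the derivation $x\mapsto\chi([y,x])+[y,x]_\fp$, where the subscript denotes the component in $\fp$. So the term of lowest polynomial order of an invariant is killed by all the constant derivations $x\mapsto\chi([y,x])$. Their common kernel in $\fp$ is $\fg^e$, because $[e,\fp]\subset\fg_{\geq1/2}$ and this space is dual to $\fn$. Hence the lowest term lies in $\Sym(\fg^e)$, which gives the first two claims.

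The Poisson bracket is computed in $\Sym(\fg)$, after which each $y\in\fm$ is replaced by $\chi(y)$. Two terms of order at least $2$ contribute only in order at least $2$. So do a linear term and a term of order at least $2$, since $[\fg^e,\fp]\subset\fp$.
\finprf

\subsection{The datum of a nilpotent element}

Let $M_0=fV$, so that $V=M_0\oplus\ker e$. A vector $\xi\in\ker e$ of weight $(p-1)/2$ determines a Jordan chain $\xi_0=\xi,\xi_1,\dots,\xi_{p-1}$, with $\xi_s\in M_0$ and $e\xi_s=\xi_{s-1}$ for $s\geq1$. On the space of such vectors, $J(\xi,\eta)=g(\xi,\eta_{p-1})$ is a nondegenerate form of symmetry $(-1)^{p-1}$, and
\begin{equation}\label{gram}
g(\xi_s,\eta_t)=(-1)^s\delta_{s+t,p-1}J(\xi,\eta).
\end{equation}
Chains of different lengths are orthogonal. The weight spaces $M_1,\dots,M_m$ of $\ker e$, in increasing order, therefore form a datum $\pi$, in which the $p_a$ are the sizes of the Jordan blocks. We may also split a weight space into $J$-orthogonal summands. We call any datum obtained in this way a \emph{datum of $e$}. Every datum occurs, with $V=\bigoplus M_a\otimes\CC^{p_a}$.

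For $a\leq b$, $\xi\in M_a$, $\eta\in M_b$ and $1\leq r\leq p_a$, put
\[
Z_{ab}^{(r)}(\xi,\eta)=\sum_{s+t=p_a-r}(-1)^sX(\xi_s,\eta_t).
\]
These are the highest weight vectors in the Clebsch--Gordan decomposition of $\Lambda^2V$. So their entries span $\fg^e$, and the only linear relations between them say that $Z_{aa}^{(r)}$ has the symmetry (\ref{l0}). From (\ref{osp}) and (\ref{gram}),
\begin{equation}\label{ZZ}
[(Z_{ab}^{(r)})_{ij},(Z_{b,b+1}^{(1)})_{kl}]=(J_b)_{kj}\,(Z_{a,b+1}^{(r)})_{il}\qquad(a<b).
\end{equation}

\subsection{A solution acting on $\cq$}

In the rest of this section, $\ce$ is the superalgebra of right $\cw$-linear operators on $\cq$ that raise the Kazhdan degree by a bounded amount. The least such bound is the degree of the operator. As the filtration of $\cq$ is bounded below, $\ce$ is complete. It contains the left action of $U(\fg)$ and the operators $\ad y$, $y\in\fn$. The algebra $\Sym(\fp)$ sits in $\gr\ce$ as multiplication operators.

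Put $\kappa=-\sdim M_0$ and
\[
\bS(u)=\Big(u+\frac{1+\kappa}2\Big)g+X.
\]
This is a solution of parameter $\kappa$ on $V$, since (\ref{comp}) reduces to (\ref{osp}). We use a weight basis adapted to $V=M_0\oplus M_1\oplus\dots\oplus M_m$, and write $|\alpha|$ for the weight of an index $\alpha$. With $\deg u=1$, the entry $\bS_{\alpha\beta}$ has degree at most $1+|\alpha|+|\beta|$. Its symbol in that degree is given by
\begin{equation}\label{symb}
\bar\bS(\xi,\eta)=g(\xi,(u-e)\eta)+X(\xi,\eta)_\fp.
\end{equation}
The form $\omega(\xi,\eta)=-g(\xi,e\eta)$ is skew, and it is nondegenerate on $M_0$.

\begin{prop}\label{prop.gauss}
The solution $\bS$ is decomposable for $V=M_0\oplus\dots\oplus M_m$, where $M_0$ is omitted if $e=0$. Its Gauss components have the following properties.
\begin{itemize}
\item[(i)] The entries of $D$, $\wt D$, $E$, $F$ satisfy $\deg D_{\alpha\beta}\leq1+|\alpha|+|\beta|$, $\deg\wt D^{\alpha\beta}\leq-1-|\alpha|-|\beta|$, and $\deg E^\alpha_\beta,\ \deg F^\alpha_\beta\leq|\beta|-|\alpha|$. In $F^\alpha_\beta$, the row index is $\beta$.
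\item[(ii)] The series $\wt D_0$, $F_{b0}$, $D_1$ and $D_1E_{12}$ contain no negative powers of $u$.
\item[(iii)] For $a\geq1$, the symbols of $D_a$ and $B_a$ have coefficients in $\Sym(\fp)$. Up to terms of order at least $2$ in $\fp$, they are
\[
J_au^{p_a}+\sum_{r=1}^{p_a}Z_{aa}^{(r)}u^{p_a-r}\qquad\text{and}\qquad\sum_{r=1}^{p_a}\wt J_aZ_{a,a+1}^{(r)}u^{-r}.
\]
\end{itemize}
\end{prop}

\prf
On $M_0$, write $\bar\bS=\omega+\nu$. The entry $(\wt\omega\nu)^\alpha_\beta$ vanishes unless $|\beta|>|\alpha|$, so $\wt\omega\nu$ is nilpotent. Hence this block has a homogeneous inverse over $\Sym(\fp)[u]$. Let $\bar L$ be its Schur complement, a form on $\ker e$.

For $\xi\in M_a$, $a\geq1$, put $\xi(u)=\sum_su^s\xi_s$. Then $(u-e)\xi(u)=u^{p_a}\xi_{p_a-1}$, which is $g$-orthogonal to $M_0$. So, for the scalar part of (\ref{symb}), $\xi(u)$ is orthogonal to $M_0$ as a second argument, and $\xi(-u)$ as a first argument. It follows that, to first order in $\fp$,
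\begin{equation}\label{Lbar}
\bar L(\xi,\eta)=\delta_{ab}\,u^{p_a}J_a(\xi,\eta)+X(\xi(-u),\eta(u))_\fp\qquad(\xi\in M_a,\ \eta\in M_b).
\end{equation}
In particular, the scalar part of $\bar\bS$ on $M_0\oplus\dots\oplus M_a$ is invertible over $\CC[u,u^{-1}]$. A geometric series then gives a homogeneous inverse of $\bar\bS$ on this subspace, over $\Sym(\fp)((u^{-1}))$. The series converges because $\fp$ has positive degree.

Lift this inverse coefficient by coefficient to $\ce\langle u\rangle$. The lift inverts the restriction of $\bS$ up to terms of lower degree, and a second geometric series corrects it, by completeness. This proves decomposability and (i). It also shows that the symbols of the Gauss components of $\bS$ are the Gauss components of $\bar\bS$.

On $M_0$ the construction uses no negative powers of $u$. So there are none in $\wt D_0$, in $F_{b0}$, or in the Schur complement of $D_0$, which has $D_1$ and $D_1E_{12}$ among its blocks. This is (ii).

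To first order, the symbols of $D_a$ and $E_{a,a+1}$ are $\bar L_{aa}$ and $u^{-p_a}\wt J_a\bar L_{a,a+1}$. Thus (iii) follows from (\ref{Lbar}). No linear term multiplies $u^k$ in $\bar L_{aa}$ for $k\geq p_a$, because $\bar L_{aa}$ has degree $p_a$.
\finprf

\subsection{Construction of the generators}

Let $\cn=\{x\in\ce:x\bar1\in\cw\}$ and $\cj=\{x\in\ce:x\bar1=0\}$. By right $\cw$-linearity, $\cn$ is a subalgebra, $\rho(x)=x\bar1$ is a filtered homomorphism $\cn\to\cw$, and $\cj\cn\subset\cj$. The left ideal $\cj$ contains every operator of negative degree, so $\cj$ and $\cn$ are closed. We write $\equiv$ for congruence of all coefficients modulo $\cj$.

\begin{prop}\label{prop.inv}
For $a\geq1$, the coefficients of $D_a$, $\wt D_a$, $B_a$ and $C_a$ lie in $\cn$.
\end{prop}

\prf
Fix $a\geq1$, and split $V$ into the two blocks $V'=M_0\oplus\dots\oplus M_{a-1}$ and $V''=M_a\oplus\dots\oplus M_m$. Let $\bE$, $\bF$ be the off-diagonal Gauss blocks for this splitting, and $\bD$ the Schur complement on $V''$. Below, $\alpha$ is an index of $V'$, and $i,j,k$ are indices of $V''$.

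\emph{Step 1.} Suppose that $|\alpha|>(p_a-1)/2$. Then $\alpha$ belongs to $M_0$. Comparing the two Gauss decompositions gives
\[
\bF^\alpha_k=F^\alpha_k-\bF^q_kF^\alpha_q,
\]
where $q$ runs over $M_1\oplus\dots\oplus M_{a-1}$. By property \ref{prop.gauss} (i) and (ii), all coefficients of $F^\alpha_q$ have negative degree. So $\bF^\alpha_k\equiv F^\alpha_k$, and the same two statements give
\begin{equation}\label{step1}
(\bF^\alpha_k)^-\equiv0,\qquad\text{and}\qquad \bF^\alpha_k\equiv\bE^\alpha_k\equiv0\ \text{ if }|\alpha|>|k|.
\end{equation}
For $\bE$ we used $\bF^\alpha_k(u)=\bE^\alpha_k(u^*)$, which is (\ref{FE}).

\emph{Step 2.} We claim that
\begin{equation}\label{step2}
\bF^\alpha_k(u)\,\bD_{ji}(u)\equiv0\qquad\text{if }|\alpha|>|i|,|j|,|k|.
\end{equation}
Put $T_{kji}(u,v)=\bE^\alpha_k(v)\bD_{ji}(u)$. By (\ref{DpE}) and (\ref{step1}),
\[
T_{kji}(u,v)\equiv-\frac{T_{jki}(u,v)-T_{jki}(u,u^*)}{v-u^*}.
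\]
The operation on the right preserves congruences and lowers the degree. Iterating, $T_{kji}$ is congruent to series of arbitrarily low degree, so $T_{kji}\equiv0$. Setting $v=u^*$ gives (\ref{step2}).

\emph{Step 3.} Let $y\in\fn$, and let $\partial$ be the derivation $[\ad y,\,\cdot\,]$ of $\ce$. An operator $x$ lies in $\cn$ exactly when $\partial x\equiv0$ for all such $y$. Since $g$ is invariant, $\partial\bS(\xi,\eta)=\bS(y\xi,\eta)+\bS(\xi,y\eta)$. Differentiating the Schur complement, we get
\begin{equation}\label{var}
\partial\bD_{ki}=\big(y^j_k-\bF^\alpha_k\,y^j_\alpha\big)\bD_{ji}+\bD_{kj}\big(y^j_i-y^j_\alpha\,\bE^\alpha_i\big).
\end{equation}
Here a matrix entry $y^\gamma_\beta$ vanishes unless $|\gamma|<|\beta|$.

Take $i$ in $M_a$, so that $|i|\leq|j|$ for all $j$. The second term of (\ref{var}) is then $\equiv0$ by (\ref{step1}). In the first term, the summands with $|j|\geq|k|$ are $\equiv0$ by (\ref{step2}).

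If $k$ is also in $M_a$, nothing is left. Thus $\partial D_a\equiv0$, and $D_a$ has coefficients in $\cn$. By property \ref{prop.gauss}, $\rho(D_a)$ is a Laurent series with leading term $J_au^{p_a}$. Lift its inverse to a series $D'$ over $\cn$. Then $D_aD'\equiv1$, so $\wt D_a\equiv D'$, and $\wt D_a$ has coefficients in $\cn$.

If $k$ is in $M_{a+1}$, only the $j$ in $M_a$ are left. This block of $\bD$ is $F_{a+1,a}D_a$, so
\[
\big(\partial(F_{a+1,a})^j_k-y^j_k+\bF^\alpha_k\,y^j_\alpha\big)(D_a)_{ji}\equiv0.
\]
Since $\cj\cn\subset\cj$, we may multiply on the right by $\wt D_a$. Taking negative parts and using (\ref{step1}), we find $\partial F_{a+1,a}^-\equiv0$. By (\ref{FE}), $B_a$ has coefficients in $\cn$. So does $C_a$, by (\ref{Cbr}).
\finprf

\begin{prop}\label{prop.hom}
The series $\rho(D_a)$, $\rho(B_a)$, $\rho(C_a)$, $a\geq1$, define a filtered homomorphism $\Phi:\bar Y_\pi\to\cw$.
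\end{prop}

\prf
Apply $\rho$ to the relations of property \ref{prop.rel}. As $\kappa+\sdim M_0=0$, we obtain (\ref{r1})--(\ref{r10}) with the parameters of definition \ref{def.sh}. The leading terms and the degrees are given by property \ref{prop.gauss} and (\ref{Cbr}). The relations (\ref{trunc}) follow from property \ref{prop.gauss} (ii), because $D_1B_1=D_1E_{12}-D_1E_{12}^+$.

It remains to check (\ref{sym}) for $\rho(D_1)$. If $e=0$, then $D_1$ is a restriction of $(u+\frac12)g+X$, and the check is immediate. Otherwise we use (\ref{r3}) for the blocks $M_0$, $M_1$, with $|i|+|k|=-1$. For these indices $\wt D_0^{ki}$ has degree at most $0$ and no negative powers of $u$, so $\wt D_0^{ki}\equiv\wt\omega^{ki}$. Since $D_0$ commutes with $D_1$, we get
\[
\wt\omega^{ik}D_1(u)_{lj}-\wt\omega^{ki}D_1(-u)_{jl}\equiv\wt\omega^{ik}D_1[u,-u]_{jl}.
\]
The tensor $\wt\omega$ is skew and nonzero. Cancelling it and changing $u$ to $-u$ gives (\ref{sym}).
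\finprf

\section{Truncated shifted twisted super-Yangians and $\cw$-superalgebras\label{sec.iso}}

\subsection{$\cw(\fg,e)$ and $\bar Y_\pi$}

\begin{theo}\label{thm.main}
Let $e$ be any nilpotent element in the even part of $\fg=osp(V)$, and let $\pi$ be a datum of $e$. Then
\[
\Phi:\ \bar Y_\pi\longrightarrow\cw(\fg,e)
\]
is an isomorphism of filtered superalgebras. In other words, (\ref{r1})--(\ref{r10}), the symmetry (\ref{sym}) of $D_1$ and the truncation (\ref{trunc}) are defining relations for $\cw(\fg,e)$.
\end{theo}

\prf
By lemma \ref{lem.W}, taking the linear term of $\gr\Phi$ gives a Lie superalgebra homomorphism $\bar\fy_\pi\to\fg^e$. By property \ref{prop.gauss} (iii), it sends $\xd_a^{(r)}$ to $Z_{aa}^{(r)}$ and $\xb_a^{(r)}$ to $\wt J_aZ_{a,a+1}^{(r)}$, for $r\leq p_a$. By (\ref{defx}) and (\ref{ZZ}), it sends $\xx_{ab}^{(r)}$ to $\wt J_aZ_{ab}^{(r)}$. In view of property \ref{prop.span} and (\ref{l0}), it takes a spanning set to a basis. So it is bijective.

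Now consider the graded homomorphisms
\[
\Sym(\bar\fy_\pi)\longrightarrow\gr\bar Y_\pi\xrightarrow{\ \gr\Phi\ }\gr\cw\longrightarrow\Sym(\fg^e).
\]
The composite is a map of free supercommutative algebras on generators of positive degree, and its linear part is bijective. It is therefore an isomorphism. The first arrow is surjective, and the last is injective by lemma \ref{lem.W}. Hence all three arrows are bijective, and so is $\Phi$.
\finprf

\begin{rmk}\label{rmk.red}\rm
The second relation in (\ref{trunc}) follows from the first unless $\dim M_1=0|1$. To see this, impose only $D_1^-=0$. Then (\ref{l1}) with $r=p_1+1$ gives $\delta^k_j\beta_{il}+\delta^k_i\beta_{jl}=0$, where $\beta=J_1\xb_1^{(p_1+s)}$ and $s\geq1$. This forces $\beta=0$ if $\dim M_1\neq0|1$. The proofs of property \ref{prop.span} and of the theorem then apply to the quotient by $D_1^-$ alone.
\end{rmk}

\begin{rmk}\rm
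The smallest case of mixed parity is the principal nilpotent of $osp(1|2)$, with $(p_1,p_2)=(1,2)$, $\dim M_1=1|0$ and $\dim M_2=0|1$. Take $J_1=J_2=1$ and $z=u+\frac12$. The relations give $D_1=z$, $B_1=\theta/z$ and $D_2=u\,(z-2\theta^2/z)$. Thus $\cw=\CC[\theta]$, with $\theta$ odd of degree $\frac32$.
\end{rmk}

The theorem also gives a PBW basis for the algebra before truncation.

\begin{coro}\label{cor.pbw}
The map (\ref{surj}) is an isomorphism. The only linear relations between the entries of the $\xd_a^{(r)}$ and $\xx_{ab}^{(r)}$ in $\fy_\pi$ are (\ref{l0}).
\end{coro}

\prf
In degrees at most $p_1$, the spanning elements of property \ref{prop.span} have $r\leq p_a$. In these degrees both claims follow by mapping to $\bar Y_\pi$ and using the proof of the theorem. Multiplying all the $D_a$ by $u^2$ preserves the relations of $Y_\pi$ and replaces each $p_a$ by $p_a+2$. So $p_1$ may be taken arbitrarily large.
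\finprf

\subsection{Jordan blocks of equal parity}

For $m=1$, theorem \ref{thm.main} is the quantum version of the orthosymplectic theorem of \cite{BR}.

\begin{coro}\label{cor.rect}
If all Jordan blocks of $e$ have size $p$, then $\cw(\fg,e)$ is the quotient of $Y(\ker e,J,p)$ by $S^-=0$. In terms of $s(u)=\sum s^{(r)}u^{-r}$, this condition is
\begin{equation}\label{brown}
s^{(r)}=0\quad(p\text{ even}),\qquad s^{(r)}+\tfrac12s^{(r-1)}=0\quad(p\text{ odd}),\qquad\text{for }r>p.
\end{equation}
\end{coro}

For Lie algebras this is the theorem of Brown \cite{Br1}. The correction for odd $p$ is not visible at the Poisson level.

We now show that $Y_\pi$ is a subalgebra of a twisted super-Yangian whenever the $p_a$ have the same parity. We use the oscillator Lax matrices of \cite{BFLMS}, whose link with shifts of Yangians is studied in \cite{FPT}. Let $\varphi_1,\dots,\varphi_{m-1}$ be polynomials, each a product of factors $\gamma-u$ with $\gamma\in\CC$.

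\begin{lem}\label{lem.shift}
Let $S$ be a decomposable solution of parameter $0$, over any complete filtered superalgebra $\ce$. Then the series
\[
D_b^\varphi(u)=D_b(u)\prod_{a<b}\varphi_a(u)\varphi_a(-u-n_a),\qquad B_a^\varphi=(\varphi_aE_{a,a+1})^-
\]
satisfy (\ref{r1})--(\ref{r10}), together with series $C_a^\varphi$ determined by (\ref{Cbr}).
\end{lem}

\prf
We use induction on $\sum\deg\varphi_a$, starting from property \ref{prop.rel}. Suppose that $\varphi_a$ has the factor $\ell(u)=\gamma-u-n_a$. Split $M$ into $M_1\oplus\dots\oplus M_a$, with indices $\alpha,\beta$, and the remaining blocks, with indices $j,k$. Let $\mathcal A$ be the Weyl superalgebra on the entries of two matrices $x,y$, with $[y^j_\alpha,x^\beta_k]=\delta^j_k\delta^\beta_\alpha$. Put
\[
T(u)=\begin{pmatrix}1&0\\x&1\end{pmatrix}\begin{pmatrix}1&0\\0&u+\gamma\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}=u\Pi+K,
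\]
where $\Pi$ is the projector on the second block. The RTT relation for $T$ amounts to $[K_1,K_2]=P(\Pi_1K_2-K_1\Pi_2)$, which follows from the relations of $\mathcal A$. Since $x^\alpha_ky^j_\alpha=y^j_\alpha x^\alpha_k-n_a\delta^j_k$, the transpose satisfies
\[
T^t(-u)=\begin{pmatrix}1&0\\y^t&1\end{pmatrix}\begin{pmatrix}1&0\\0&\ell(u)\end{pmatrix}\begin{pmatrix}1&x^t\\0&1\end{pmatrix}.
\]
The matrix $S'(u)=T(u)S(u)T^t(-u)$ is again a solution of parameter $0$. This is the usual coideal calculation \cite[ch.~2]{Mo}, which uses only the RTT relation and its partial transposes.

Set $\deg x=-\deg y=N$ and complete $\ce\otimes\mathcal A$. For large $N$, the matrix
\[
S''=\begin{pmatrix}1&y\\0&1\end{pmatrix}S\begin{pmatrix}1&0\\y^t&1\end{pmatrix}
\]
differs from $S$ by terms of very low degree. So it has a Gauss decomposition over the closure $\ce''$ of $\ce\otimes\CC[y]$. Hence $S'$ is decomposable. Its blocks $D'_b$ and $E'_{b,b+1}$ are those of $S''$, except that
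\[
D'_b=\ell(u)\,\ell(-u-n_a)\,D''_b\quad(b>a),\qquad E'_{a,a+1}=\ell(u)\,E''_{a,a+1}+(x^t)_{a,a+1}.
\]
Apply the induction hypothesis to $S'$, with $\varphi_a/\ell$ in place of $\varphi_a$. The term $x^t$ disappears on taking negative parts, so the resulting relations hold in $\ce''$. The filtered homomorphism $\ce''\to\ce$, $y\mapsto0$, turns them into the required ones.
\finprf

\begin{theo}\label{thm.emb}
Suppose that $\sigma_a=2k_a$ is even for all $a$. Choose $\varphi_a$ of degree $k_a$, and put $M=\bigoplus M_a$, $J=\bigoplus(-1)^{(p_a-p_1)/2}J_a$. Then $D_a\mapsto D_a^\varphi$, $B_a\mapsto B_a^\varphi$ defines an embedding $Y_\pi\to Y(M,J,p_1)$, which is also injective on the associated graded algebras.
\end{theo}

\prf
The series $D_a^\varphi$ has leading term $J_au^{p_a}$, and $D_1^\varphi=D_1$ satisfies (\ref{sym}). So lemma \ref{lem.shift} gives a filtered homomorphism. Let $\xs_{ab}^{(r)}$ be the blocks of the class of $S^{(r)}$ in the linearization of $Y(M,J,p_1)$. For $a<b$, (\ref{comp}) gives
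\[
[(\xs_{ab}^{(r)})_{ij},(\xs_{b,b+1}^{(s)})_{kl}]=J_{kj}\,(\xs_{a,b+1}^{(r+s-1)})_{il}.
\]
Hence $\xd_a^{(r)}\mapsto\pm\xs_{aa}^{(r)}$ and $\xx_{ab}^{(r)}\mapsto\pm\wt J_a\xs_{ab}^{(r+k_a+\dots+k_{b-1})}$. By corollary \ref{cor.pbw}, applied to both algebras, the associated graded map is a map of free supercommutative algebras with injective linear part. It is therefore injective.
\finprf

\begin{coro}\label{cor.D}
Let $\fg=so(N)$, and let the Jordan blocks of $e$ have sizes of the same parity. Then the truncated shifted twisted Yangian attached to $(\fg,e)$ in \cite{LPTTW} is isomorphic to $\cw(\fg,e)$ as a filtered algebra. Thus theorem F of \cite{LPTTW} holds in type $D$ for any number of blocks.
\end{coro}

\prf
By \cite[theorem B]{LPTTW}, their shifted twisted Yangian is a subalgebra of the twisted Yangian. It is generated by the coefficients of the diagonal Gauss blocks, and by the coefficients of order greater than $k_a$ of the blocks next to the diagonal. By (\ref{FE}), this subalgebra is the image of $Y_\pi$ in theorem \ref{thm.emb}, with $\varphi_a=(\gamma_a-u)^{k_a}$ and $\gamma_a$ matching the origin of the spectral parameter.

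Their truncation ideal contains the elements (\ref{brown}) of the first block, that is, the coefficients of $D_1^-$. As $M_1$ is purely even, theorem \ref{thm.main} and remark \ref{rmk.red} show that their truncated algebra is a filtered quotient of $\cw(\fg,e)$. By \cite[theorem E]{LPTTW}, its associated graded algebra is the ring of functions on the Slodowy slice. This ring has the Hilbert series of $\Sym(\fg^e)$, so the quotient map is an isomorphism.
\finprf

\appendix

\section{General settings}

\subsection{Indices and signs\label{app.signs}}

A tensor with entries in a superalgebra $\ce$ is an even linear map from a tensor product of finite-dimensional superspaces to $\ce$. A lower index stands for an argument in a given superspace, and an upper index for an argument in its dual. Juxtaposition is the tensor product followed by the multiplication of $\ce$. A change in the order of the indices stands for composition with graded flips. A repeated index stands for insertion of the canonical element, and $\delta^i_j$ is the pairing.

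With these rules, $[A_{ij},B_{kl}]=A_{ij}B_{kl}-B_{kl}A_{ij}$ is the supercommutator, $g_{ij}=g_{ji}$ expresses supersymmetry, and $\delta^i_i$ is the superdimension. An element $y\in\fn$, as in (\ref{var}), is treated as one more argument. All our index manipulations are identities between such maps. We never divide by a superdimension. We do cancel nonzero scalar tensors with free indices, such as $\delta^k_i$, by taking a nonzero component.

\subsection{Series\label{app.series}}

A complete filtered superalgebra $\ce$ has an increasing, exhaustive and separated filtration indexed by $\frac12\ZZ$, in which every sum of terms with degrees tending to $-\infty$ converges. A nonnegatively filtered superalgebra is complete.

Give $u$ and $v$ degree $1$, and consider the elements of $\ce[[u^{-1},v^{-1}]][u,v]$ whose terms have total degree bounded above. They form a filtered ring, and $\ce\langle u,v\rangle$ is its completion. The ring $\ce\langle u\rangle$ is defined in the same way. Their elements are determined by their coefficients, and may contain infinitely many positive powers.

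Taking positive or negative parts, and substituting $\pm u+\gamma$ for $u$ or $v$, do not raise the degree. A divided difference lowers it by at least $1$. These operations, and residues, therefore extend to the completions. The elements $u\pm v+\gamma$ are not zero divisors, as one sees on symbols, so we may invert them during a calculation.

The series $\phi^+[u,v]$ has only nonnegative powers of $u$ and $v$, and $\phi^-[u,v]$ has only negative ones. For $u^*=-u+\gamma$,
\begin{equation}\label{res}
\Res_u\phi[u,v]=-\phi^-(v),\qquad\Res_u\phi[u^*,v]=\phi^-(v).
\end{equation}
Write $(\ )^{--}$ for the part negative in both variables. A product such as $\phi^+[u,v](\psi(u)-\psi(v))$ has no such part. Hence
\begin{equation}\label{mm}
\big((u-v)\,\phi[u,v]\,\psi[u,v]\big)^{--}=(u-v)\,\phi^-[u,v]\,\psi^-[u,v].
\end{equation}
The residue in $u$ of (\ref{mm}) is $\phi^-(v)\psi^-(v)$.

\section{Calculation of the relations\label{app.rel}}

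Here we prove property \ref{prop.rel}.

\subsection{Two blocks}

Let $S$ be a decomposable solution of parameter $\kappa$ on $M=M'\oplus M''$, and write
\[
S=\begin{pmatrix}D&DE\\FD&FDE+D'\end{pmatrix},\qquad n=\sdim M',\qquad u^*=-u-\kappa-n,\qquad w=u+v+\kappa.
\]
In $E^k_l$ and $F^k_l$, the upper index is in $M'$ and the lower one in $M''$. The first lemma is standard for twisted Yangians \cite{Mo}.

\begin{lem}\label{lem.schur}
The matrix $S^\vee(u)=\wt S(-u)$ is a solution of parameter $-\kappa-\sdim M$. The blocks $D$ and $D'$ are solutions of parameters $\kappa$ and $\kappa+n$, and the entries of $D(u)$ commute with those of $D'(v)$.
\end{lem}

\prf
We have $R'(w)^{-1}=R'(-w-\sdim M)$. Inverting the two products $S_1R'S_2$ and $S_2R'S_1$ in (\ref{rsrs}) gives the first claim. Since (\ref{comp}) contains no summation, a restriction of a solution is a solution with the same parameter. This applies to $D$, and to the block $\wt D'(-u)$ of $S^\vee$. Applying the first claim to this block gives the parameter of $D'$.

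Finally, (\ref{rsrs}) implies $\wt S_2(v)RS_1(u)R'=R'S_1(u)R\wt S_2(v)$. Take both indices of the first space in $M'$ and both indices of the second in $M''$. The terms with $P$ or $Q$ vanish, and we are left with $[D_{ij}(u),\wt D'(v)^{kl}]=0$.
\finprf

\begin{lem}\label{lem.two}
With $H^{ki}_{jl}=\wt D^{ki}D'_{jl}$, one has
\begin{align}
F^k_l(u)&=E^k_l(u^*),\label{FE}\\
[E^k_l(v),D_{ij}(u)]&=\delta^k_jD_{iq}(u)E^q_l[u,v]+\delta^k_iE^q_l[u^*,v]D_{qj}(u),\label{DE}\\
[E^k_l(v),D'_{ij}(u)]&=-D'_{il}(u)E^k_j[u,v]-E^k_i[u^*,v]D'_{lj}(u),\label{DpE}\\
H^{ik}_{lj}(u)-H^{ki}_{jl}(u^*)&=H^{ik}_{jl}[u,u^*],\label{HH}\\
[E^i_j(u),E^k_l(v)]&=(u-v)E^k_j[u,v]E^i_l[u,v]-H^{ki}_{jl}[u^*,v].\label{EE}
\end{align}
\end{lem}

\prf
The summation indices $q,q'$ run over $M'$, and we write $\Delta=E[u,v]$.

\emph{Relations (\ref{FE}) and (\ref{DE}).} Take $i,j,k$ in $M'$ and $l$ in $M''$. Then $\Sigma_{ik,jl}(u,v)=\Sigma_{ik,jq}(u,v)E^q_l(v)$. Insert this in (\ref{comp}) and use (\ref{comp}) for $D$. We get
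\begin{equation}\label{star}
\Sigma_{ki,lj}(v,u)=\Sigma_{ki,qj}(v,u)E^q_l(v)+\Sigma_{ki,jq}(v,u)\Delta^q_l.
\end{equation}
Cancel $D(v)$ on the left. With $A^k_{ijl}=D_{ij}(u)E^k_l(v)+\delta^k_jD_{iq}(u)\Delta^q_l$, the result is
\[
E^k_l(v)D_{ij}(u)-A^k_{ijl}=\delta^k_iN_{jl},\qquad\text{where}\qquad wN_{jl}=A^q_{qjl}-F^q_l(u)D_{qj}(u).
\]
Contract $k$ with $i$ in the first equation, and add the second. Since $w+n=v-u^*$, this gives
\[
\big(E^q_l(v)-F^q_l(u)\big)D_{qj}(u)=(v-u^*)N_{jl}.
\]
The first equation shows that $N$ has entries in $\ce\langle u,v\rangle$. So we may set $v=u^*$, which gives (\ref{FE}). Then $N_{jl}=E^q_l[u^*,v]D_{qj}(u)$, and (\ref{DE}) follows.

\emph{Relation (\ref{DpE}).} Multiplying (\ref{DE}) by $\wt D(u)$ on both sides gives
\[
[E^k_l(v),\wt D^{ij}(u)]=-E^i_l[u,v]\wt D^{kj}(u)-\wt D^{ik}(u)E^j_l[u^*,v].
\]
Apply this to $S^\vee$ with the blocks in reverse order. There $\wt D(u)$ becomes $D'(-u)$, and $E(u)$ becomes $-F(-u)$. After changing the signs of $u$ and $v$, we obtain
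\[
[F^k_l(v),D'_{ij}(u)]=F^k_i[u,v]D'_{lj}(u)+D'_{il}(u)F^k_j[u^*,v].
\]
By (\ref{FE}), replacing $v$ by $v^*$ gives (\ref{DpE}).

\emph{Relations (\ref{HH}) and (\ref{EE}).} Take $i,k$ in $M'$ and $j,l$ in $M''$. Then
\[
\Sigma_{ik,jl}(u,v)=\Sigma_{ik,jq}(u,v)E^q_l(v)+w^{-1}D_{ik}(u)D'_{jl}(v).
\]
For the first term, use (\ref{star}) with $u$ and $v$ exchanged. For the second, use $\Sigma_{ik,qq'}(u,v)\wt D^{q'q}(v)=(1+n/w)D_{ik}(u)$. This gives $\Sigma_{ik,jl}=\Sigma_{ik,qq'}\Omega^{qq'}_{jl}$, where
\[
\Omega^{ik}_{jl}(u,v)=E^i_j(u)E^k_l(v)+\Delta^k_jE^i_l(v)+\frac{H^{ki}_{jl}(v)}{v-u^*}.
\]
Insert this in (\ref{comp}), use (\ref{comp}) for $D$, and cancel the invertible matrix $D_2(v)R'(w)D_1(u)$ on the left. We find
\[
\Omega^{ik}_{jl}(u,v)-\Omega^{ki}_{lj}(v,u)=\frac{\Omega^{ki}_{jl}(u,v)-\Omega^{ki}_{jl}(v,u)}{u-v},
\]
that is,
\begin{equation}\label{EE0}
[E^i_j(u),E^k_l(v)]=\Delta^i_lE^k_j(u)-E^k_j(v)\Delta^i_l-\Delta^i_j\Delta^k_l+\frac{H^{ik}_{lj}(u)-H^{ki}_{jl}(v)-H^{ik}_{jl}[u,v]}{v-u^*}.
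\end{equation}
The last numerator must vanish at $v=u^*$, which is (\ref{HH}). The fraction then equals $-H^{ki}_{jl}[u^*,v]-H^{ik}_{jl}[u,u^*,v]$, where the last term is the second divided difference.

Let $K^{ik}_{jl}(u,v)$ be the left side of (\ref{EE}) minus its right side. By (\ref{EE0}),
\[
K^{ik}_{jl}(u,v)=[\Delta^i_l,E^k_j(u)]-\Delta^i_j\Delta^k_l-H^{ik}_{jl}[u,u^*,v].
\]
By the definition of $K$, the right side equals $\big(K^{ki}_{jl}(u,v)-K^{ki}_{jl}(u,u)\big)/(u-v)$. A divided difference lowers the degree, so $K=0$.
\finprf

We return to $m$ blocks. Restrict $S$ to the first $b$ blocks, and take the Schur complement of the first $a-1$. By lemma \ref{lem.schur}, the result is a solution of parameter $\kappa+n_{a-1}$ on $M_a\oplus\dots\oplus M_b$. Its Gauss components are the corresponding components of $S$. This gives (\ref{r1}), and it reduces each of (\ref{r3})--(\ref{r10}) to the case $a=1$. The same lemma shows that the Gauss components within the first $a$ blocks commute with those within the last $m-a$ blocks. This gives (\ref{r2}).

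Relation (\ref{r3}) is (\ref{HH}). Relations (\ref{r4}) and (\ref{r5}) are the parts of (\ref{DE}) and (\ref{DpE}) that are negative in $v$. Relation (\ref{r6}) follows from (\ref{EE}) and (\ref{mm}). Its residue in $u$, for any splitting into two blocks, is
\begin{equation}\label{thB}
[\theta^i_j,B^k_l]=B^k_jB^i_l-(H^{ki}_{jl})^-.
\end{equation}

\subsection{Three and four blocks}

\emph{Relation (\ref{r7}).} Take three blocks and merge the first two. Let $\bD$ be the restriction of $S$ to $M_1\oplus M_2$. The upper Gauss block $\bE$ of the merged splitting has block rows $\bar E_{13}=E_{13}-E_{12}E_{23}$ and $E_{23}$. Apply (\ref{DE}) to $\bE$ and $\bD$, with $i$ in $M_1$ and $j,k$ in $M_2$. Cancel $D_1(u)$, which commutes with $E_{23}$. We get
\begin{equation}\label{E12}
\begin{split}
[E_{12}(u)^i_j,E_{23}(v)^k_l]&=-\delta^k_j\big(\bar E_{13}[u,v]+E_{12}(u)E_{23}[u,v]\big)^i_l\\
&=\delta^k_j\big(E_{12}[u,v]E_{23}(v)-E_{13}[u,v]\big)^i_l.
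\end{split}
\end{equation}
The product rule $(B_1E_{23}^+)[u,v]=B_1(u)E_{23}^+[u,v]+B_1[u,v]E_{23}^+(v)$ shows that
\[
\big(B_1[u,v]E_{23}^+(v)\big)^{--}=(B_1E_{23}^+)^-[u,v].
\]
So the part of (\ref{E12}) negative in both variables is (\ref{r7}), with $C_1$ as in (\ref{BC}).

Taking instead a residue of (\ref{E12}) by means of (\ref{res}), and then the positive part, we get
\begin{align}
[(\theta_1)^i_j,(E_{23}^+)^k_l]&=-\delta^k_j\big((B_1E_{23}^+)^+\big)^i_l,\label{p1}\\
[(\theta_2)^i_j,(E_{12}^+)^k_l]&=-\delta^i_l\big((E_{12}^+B_2)^+\big)^k_j.\label{p2}
\end{align}

\emph{Relation (\ref{r8}).} Now merge $M_2$ and $M_3$. Then (\ref{thB}), with $j$ in $M_2$ and $l$ in $M_3$, gives
\[
[(\theta_1)^i_j,(E_{13}^-)^k_l]=(B_1)^k_j(E_{13}^-)^i_l-\big((H_1)^{ki}_{jq}(E_{23})^q_l\big)^-.
\]
On the other hand, (\ref{thB}) for $B_1$, together with (\ref{p1}) and the Leibniz rule, gives
\[
\big[(\theta_1)^i_j,\big((B_1E_{23}^+)^-\big)^k_l\big]=(B_1)^k_j\big((B_1E_{23}^+)^-\big)^i_l-\big((H_1)^{ki}_{jq}(E_{23}^+)^q_l\big)^-.
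\]
The difference of these two equations is (\ref{r8}).

\emph{Relations (\ref{r9}) and (\ref{r10}).} Merge $M_1$ and $M_2$ again, and put $\bB=\bE^-$. If there is a fourth block, let $\bC$ be the series $C_1$ of the splitting $(M_1\oplus M_2,M_3,M_4)$. The rows of $\bB$ and $\bC$ in $M_2$ are $B_2$ and $C_2$. Let $(\Gamma,\Psi)$ be either $(\bB,D_3)$ or $(\bC,D_3B_3)$. By (\ref{thB}) in the first case and (\ref{r8}) in the second, for $i$ in $M_2$,
\begin{equation}\label{Gam}
[(\theta_2)^i_j,\Gamma^k_l]=\bB^k_j\Gamma^i_l-\big(\wt\bD^{ki}\Psi_{jl}\big)^-.
\end{equation}
Here $\wt\bD^{ki}=(\wt D_2)^{ki}$ for $k$ in $M_2$, and $\wt\bD^{ki}=-(E_{12}\wt D_2)^{ki}$ for $k$ in $M_1$.

For $k$ in $M_1$, put $\widehat\Gamma^k_l=\Gamma^k_l+\big((E_{12}^+)^k_q\Gamma^q_l\big)^-$, with $q$ running over $M_2$. Expanding the definitions gives
\[
\widehat\bB=\bar E_{13}^-+(E_{12}^+B_2)^-=\bar C_1.
\]
Since $\theta_3$ commutes with $E_{12}$, relation (\ref{Cbr}) for the merged splitting gives
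\[
[(\bar C_1)^k_s,(\theta_3)^t_l]=\delta^t_s\,\widehat\bC^k_l.
\]
Finally, by (\ref{Gam}) and (\ref{p2}),
\begin{align*}
[(\theta_2)^i_j,\widehat\Gamma^k_l]&=(\bar E_{13}^-)^k_j\Gamma^i_l+\big((E_{12}\wt D_2)^{ki}\Psi_{jl}\big)^-+\big((E_{12}^+B_2)^-\big)^k_j\Gamma^i_l-\big((E_{12}^+\wt D_2)^{ki}\Psi_{jl}\big)^-\\
&=(\bar C_1)^k_j\Gamma^i_l+\big((B_1\wt D_2)^{ki}\Psi_{jl}\big)^-.
\end{align*}
The two choices of $(\Gamma,\Psi)$ give (\ref{r9}) and (\ref{r10}). This completes the proof of property \ref{prop.rel}.
\finprf

\end{document}
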